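\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\ap}{\mathfrak a}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bs}{\backslash}

\title{The Piatetski-Shapiro--Shalika expansion for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A cusp form on $\GL_n$ is the sum of the mirabolic translates of its Whittaker coefficient. We extend this formula of Piatetski-Shapiro and Shalika to every connected reductive group $G$ over a global field. To each point of the vectorial building of $G$ we attach a set of Fourier coefficients, selected by an explicit semistability condition. Our theorem says that every automorphic form is the absolutely convergent sum of these coefficients, each taken once and with no auxiliary integrals. For next-to-minimal forms on simply laced groups, this is a closed formula in Whittaker coefficients. The same method extends the Bernstein--Zelevinsky filtration to all reductive groups over non-archimedean local fields.
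\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $F$ be a global field with ring of adeles $\A$, and let $\psi$ be a nontrivial character of $F\bs\A$. Let $G$ be a connected reductive group over $F$, with Lie algebra $\g$. For a split unipotent subgroup $N$, we give $[N]=N(F)\bs N(\A)$ the invariant measure of mass one.

\subsubsection{}
A theorem of Piatetski-Shapiro \cite{PS} and Shalika \cite{Sh} recovers a cusp form $\varphi$ on $\GL_n$ from its Whittaker coefficient $\mathcal W$:
\begin{equation}\label{eq:PSS}
\varphi(g)=\sum_{\gamma\in U(F)\bs M(F)}\mathcal W(\gamma g).
\end{equation}
Here $U$ is the group of upper unitriangular matrices, and $M$ is the mirabolic subgroup fixing the first basis vector $e_1$. The usual proof depends on special properties of $M$. It is a long-standing problem to find a counterpart of \eqref{eq:PSS} for other groups; see \cite[\S1]{MS} and \cite[\S1.1]{GGKPS2}.

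\subsubsection{}
Whittaker coefficients alone cannot suffice, since they all vanish for a holomorphic Siegel cusp form of genus at least two. One can always expand along a central series of a maximal unipotent subgroup, but this process stops too early. Already for $\GL_n$ with $n\ge3$, it leaves terms attached to the minimal nilpotent orbit.

Jiang and Liu \cite{JL} extended \eqref{eq:PSS} to the discrete spectrum of $\GL_n$. Miller and Sahi \cite{MS} carried the inductive method over to other groups, where it gives part of the expansion, and obtained full formulas for minimal forms on $E_6$ and $E_7$. The most general result so far is an algorithm of Gourevitch, Gustafsson, Kleinschmidt, Persson and Sahi \cite{GGKPS1}. Over a number field, it expresses any automorphic form through its Levi-distinguished Fourier coefficients, by nested sums and adelic integrals. In \cite{GGKPS2} it is worked out for minimal and next-to-minimal forms on split simply laced groups. The integrals are still present in the next-to-minimal case.

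In this paper we give a closed formula for all groups and all automorphic forms. It contains no integrals apart from those defining the coefficients, and it specializes to \eqref{eq:PSS}.

\subsection{The case of $G=\GL_n$}

We first describe the index set of \eqref{eq:PSS} in a way that does not mention the mirabolic subgroup.

\subsubsection{}
A term of \eqref{eq:PSS} amounts to a complete flag $Fe_1=V_1\subset\dots\subset V_n$ with isomorphisms $V_i/V_{i-1}\to V_{i+1}/V_i$. A matrix $X$ for which $e_1$ is cyclic induces exactly one such datum, with
\[
V_i=\operatorname{span}(e_1,Xe_1,\dots,X^{i-1}e_1).
\]
The matrices inducing a given datum form an affine subspace of $\g\simeq\g^*$. So the terms of \eqref{eq:PSS} are the parts of a partition into affine subspaces.

\subsubsection{}
This flag solves an optimization problem. Let $y$ be the real filtration of $V=F^n$ that puts $Fe_1$ in a large degree $t$ and $V/Fe_1$ in degree $0$. Among the filtrations with $XV_{\ge a}\subseteq V_{\ge a-1}$ for all $a$, the one closest to $y$ has underlying flag $V_\bullet$; see Example~\ref{ex:GL}. This description makes sense for any $G$ and any $y$.

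\subsection{A linear model}

\subsubsection{}
Replace $G(F)\bs G(\A)$ for a moment by $\g(F)\bs\g(\A)$. Consider the Fourier coefficient of a function along a subspace $\n$, with respect to $f\in\n^*$. It collects the frequencies $X\in\g^*$ with $X|_\n=f$. Hence every partition of $\g^*$ into affine subspaces gives an expansion.

\subsubsection{}
On the group there are no individual frequencies, so this argument is unavailable. We use instead that our partitions come in a connected family, parametrized by $y$, which contains the trivial partition. When $y$ moves slightly, parts merge, and each merger is an abelian Fourier expansion. The sum of the series is therefore independent of $y$.

\subsection{The case of general $G$}

\subsubsection{}\label{sss:def}
Let $\B$ be the vectorial building of $G$. It is the union of the Euclidean spaces $\ap_A=X_*(A)\otimes\R$, called apartments, as $A$ runs over the maximal split tori. A point $\lambda\in\B$ determines a parabolic subgroup $P_\lambda$. It also determines unipotent subgroups $N_\lambda\supseteq N_\lambda^+$, with Lie algebras
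\[
\n_\lambda=\bigoplus_{\alpha(\lambda)\ge1}\g_\alpha,\qquad
\n_\lambda^+=\bigoplus_{\alpha(\lambda)>1}\g_\alpha .
\]
A \emph{pair} $c=(\lambda,f)$ consists of a point $\lambda\in\B$ and an $F$-linear form $f$ on $\n_\lambda/\n_\lambda^+$. It defines a character $\psi_c=\psi\circ f$ of $[N_\lambda]$, and a Fourier coefficient
\[
\varphi_c(g)=\int_{[N_\lambda]}\varphi(ng)\,\psi_c(n)^{-1}\,dn .
\]
We have $\varphi_{\gamma c}(g)=\varphi_c(\gamma^{-1}g)$ for $\gamma\in G(F)$. In characteristic zero, $(2\lambda,f)$ is essentially a Whittaker pair in the sense of \cite{GGS}, and we integrate over the part of degree at least $2$.

\subsubsection{}\label{sss:semistable}
If $\lambda\in\ap_A$, let $\supp_A(f)$ be the set of roots $\alpha$ with $\alpha(\lambda)=1$ and $f|_{\g_\alpha}\ne0$. We regard roots as vectors of $\ap_A$. Given $y\in\B$, we call the pair $(\lambda,f)$ \emph{$y$-semistable} if
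\begin{equation}\label{eq:ss}
y-\lambda\in\sum_{\alpha\in\supp_A(f)}\R_{\ge0}\,\alpha
\quad\text{for every apartment $\ap_A$ containing $\lambda$ and $y$.}
\end{equation}
Let $\Sigma_y$ be the set of $y$-semistable pairs. It is stable under $P_y(F)$.

Below, a smooth function is understood to be right invariant under a compact open subgroup of $G(\A_{\mathrm{fin}})$. The word \emph{deep} is defined in \S\ref{sss:deep}; large multiples of a generic point are deep.

\begin{thm}[Fourier expansion]\label{thm:main}
Let $\varphi$ be a smooth function on $G(F)\bs G(\A)$, of uniform moderate growth if $F$ is a number field. For every $y\in\B$,
\begin{equation}\label{eq:main}
\varphi(g)=\sum_{c\in\Sigma_y}\varphi_c(g).
\end{equation}
The series converges absolutely, uniformly on compact sets. Over a function field, it has finitely many nonzero terms at each $g$.

If $y$ is deep and $\varphi$ is cuspidal, then $\varphi_c=0$ for every $c\in\Sigma_y$ that is fixed by a noncentral split torus of $P_y$.
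\end{thm}

\begin{rem}
The last assertion is a form of distinguishedness relative to $P_y$. The nilpotent orbit of a contributing $f$ need not itself be distinguished; see Example~\ref{ex:Sp4}. The algorithm of \cite{GGKPS1} reduces such terms further, at the cost of integrals, and our theorem does not replace it for that purpose.
\end{rem}

\subsection{Small automorphic forms}

For small forms, all nonzero terms of \eqref{eq:main} are Whittaker coefficients, and the index set can be listed.

\subsubsection{}
Let $G$ be split over a number field. Fix a Borel subgroup $B=AU$ and a deep point $y\in\ap_A$ with $P_y=B$. The form $f$ of a pair extends by zero to a nilpotent element of $\g^*\simeq\g$, well defined up to conjugacy. We say that $\varphi$ is \emph{supported on} a closed $G$-stable set $Z$ if $\varphi_c=0$ whenever $f\notin Z$. Remark~\ref{rem:Matumoto} recalls a local criterion for this.

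Call a set $S$ of positive roots \emph{isolated} if its elements are pairwise orthogonal and $\R S$ contains no roots other than $\pm S$. Let $y_S$ be the orthogonal projection of $y$ to $S^\perp$. The roots in $S\cup\{\alpha:\alpha(y_S)>0\}$ are those of a maximal unipotent subgroup $N_S$, for which the elements of $S$ are simple.

\begin{thm}\label{thm:small}
Let $\varphi$ be as in Theorem~\ref{thm:main}, and assume one of the following:
\begin{enumerate}
\item[(i)] $G$ is almost simple, and $\varphi$ is supported on the closure of the minimal orbit;
\item[(ii)] $G$ is simply laced, and $\varphi$ is supported on $\{f:(\operatorname{ad}f)^3=0\}$.
\end{enumerate}
Then
\[
\varphi(g)=\sum_{S\ \mathrm{isolated}}\ \sum_{\chi}\ \sum_{u\in(U\cap N_S)(F)\bs U(F)}\ \int_{[N_S]}\varphi(nug)\,\chi(n)^{-1}\,dn ,
\]
where $\chi$ runs over the characters of $[N_S]$ that are nontrivial on exactly the root groups of $S$.
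\end{thm}

Case (ii) includes the orbits of type $2A_1$, and so covers next-to-minimal representations in types $D$ and $E$.

\subsection{Local and finite fields}

\subsubsection{}
The definition of $\Sigma_y$ makes sense over any field. Over a finite or non-archimedean local field, a smooth complex representation $\pi$ of $G(F)$ has twisted Jacquet modules $\pi_c=\pi_{N_\lambda(F),\psi_c}$. Let $\Sigma_y^r$ be the set of $(\lambda,f)\in\Sigma_y$ with $\lambda$ at distance $r$ from $y$. In the local case, the $\pi_c$ are the stalks of a sheaf on $\Sigma_y^r$.

\begin{thm}\label{thm:local-intro}
Over a non-archimedean local field, the restriction of $\pi$ to $P_y(F)$ has a finite functorial filtration. Its graded pieces are the spaces $\Gamma_c(\Sigma_y^r)$ of compactly supported sections of this sheaf. Over a finite field, $\pi\simeq\bigoplus_{c\in\Sigma_y}\pi_c$.
\end{thm}

The precise local statement is Theorem~\ref{thm:local}. For $\GL_n$ it gives the filtration by derivatives of \cite{BZ1,BZ2}. For general groups, restrictions to solvable subgroups were recently studied by Liu and Prasad \cite{LP}, who formulate conjectures in Grothendieck groups.

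\subsection{Related methods}

\subsubsection{}
The partition is modelled on the theory of optimal cocharacters of Kempf and Hesselink \cite{Ke,He}. Simpson \cite{Si} uses Griffiths-transverse filtrations with semistable associated graded in a similar way. Moving a point of a building to compare characters of filtration subgroups goes back to Moy and Prasad \cite{MP}. The deformation of a single Whittaker pair is the method of \cite{GGS,GGKPS1}. Here all pairs move at once, and this is why no root exchange integral arises. Our convergence proof uses the principle that semistability bounds heights \cite{Bu,Bo}.

\subsection{Organization of the paper}

Section~\ref{sec:pairs} constructs the partitions and describes how they vary. Section~\ref{sec:expansion} deduces Theorems~\ref{thm:main} and~\ref{thm:small} from a convergence statement, which is proved in Section~\ref{sec:convergence}. Section~\ref{sec:local} treats finite and local fields.

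\section{Semistable pairs}\label{sec:pairs}

In this section $F$ is any field. We show that $\Sigma_y$ indexes a partition of $\g^*$, and we compare the partitions for nearby values of $y$.

\subsection{The vectorial building}

\subsubsection{}\label{sss:building}
Fix a faithful representation $V$ of $G$. We give $\ap_A$ the scalar product
\[
\langle\lambda,\mu\rangle=\sum_\chi\dim(V_\chi)\,\chi(\lambda)\chi(\mu),
\]
which is rational and invariant under the Weyl group. An element $\lambda\in\ap_A$ grades every representation $R$ of $G$, and so filters it by subspaces $R_{\lambda\ge a}$. Two such elements are identified in $\B$ when they define the same filtrations. We use the following standard facts; see \cite[Chapter 4]{Co}.
\begin{itemize}
\item The stabilizer of $\lambda$ in $G(F)$ is $P_\lambda(F)$. We have $\lambda\in\ap_A$ if and only if $A\subseteq P_\lambda$.
\item The $G(F)$-orbit of $\lambda$, called its \emph{type}, meets each apartment in one orbit of the Weyl group.
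\item Any two points $\lambda,\mu$ lie in a common apartment. The maximal split tori of $P_\lambda\cap P_\mu$ are conjugate under $(P_\lambda\cap P_\mu)(F)$.
\item The number $\langle\lambda,\mu\rangle$ does not depend on the apartment. The resulting distance $d$ makes $\B$ a complete CAT(0) space, whose geodesics are the segments in apartments.
\end{itemize}
In a complete CAT(0) space, the distance to a point is a convex function. The nearest point projection to a nonempty closed convex set exists and is $1$-Lipschitz \cite[II.2.2, II.2.4]{BH}.

\subsubsection{}\label{sss:linear}
The groups $N_\lambda$ and $N_\lambda^+$ are split unipotent and normal in $P_\lambda$. There is a canonical $P_\lambda$-equivariant isomorphism
\begin{equation}\label{eq:linear}
N_\lambda/N_\lambda^+\simeq\n_\lambda/\n_\lambda^+,
\end{equation}
which was implicit in the definition of $\psi_c$. In characteristic zero it is the logarithm.

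In general, over a separable closure the left side is the direct product of the root groups with $\alpha(\lambda)=1$, and \eqref{eq:linear} is given by root coordinates. A suitable central cocharacter of the Levi quotient of $P_\lambda$ acts on these groups with a single nonzero weight. So \eqref{eq:linear} is the only isomorphism that commutes with this cocharacter and has identity differential. It is therefore $P_\lambda$-equivariant and defined over $F$.

\subsubsection{}
We say that $\lambda'$ is \emph{adjacent} to $\lambda$ if
\[
P_{\lambda'}\subseteq P_\lambda\quad\text{and}\quad
N_\lambda^+\subseteq N_{\lambda'}^+\subseteq N_{\lambda'}\subseteq N_\lambda .
\]
In that case the isomorphisms \eqref{eq:linear} for $\lambda$ and $\lambda'$ are compatible, since both are given by root coordinates for a common torus.

\begin{lem}\label{lem:adjacent}
There is $\epsilon>0$, depending only on the type of $\lambda$, such that every $\lambda'$ with $d(\lambda,\lambda')<\epsilon$ is adjacent to $\lambda$.
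\end{lem}

\begin{proof}
Put $\lambda$ and $\lambda'$ in one apartment. For small $\epsilon$, every strict inequality between a number $\alpha(\lambda)$ and $0$ or $1$ persists at $\lambda'$. This gives the required inclusions.
\end{proof}

\subsection{A partition of $\g^*$}

\subsubsection{}
For $X\in\g^*$, put
\[
C_X=\{\lambda\in\B: X|_{\n_\lambda^+}=0\}.
\]
Its intersection with an apartment is the polyhedron
\begin{equation}\label{eq:polyhedron}
\{\lambda:\ \alpha(\lambda)\le1\text{ for all roots $\alpha$ with }X|_{\g_\alpha}\ne0\}.
\end{equation}
Thus $C_X$ is convex and contains $0$. Its complement is open by Lemma~\ref{lem:adjacent}. Let $p_X(y)$ be the point of $C_X$ nearest to $y$.

The \emph{slice} of a pair $c=(\lambda,f)$ is the affine subspace
\[
[c]=\{X\in\g^*: X|_{\n_\lambda}=f\}.
\]
Note that $\lambda\in C_X$ for all $X\in[c]$.

\begin{prop}\label{prop:partition}
Let $c=(\lambda,f)$ be a pair and let $X\in[c]$. Then $c$ is $y$-semistable if and only if $p_X(y)=\lambda$. Consequently, the slices $[c]$ with $c\in\Sigma_y$ form a partition of $\g^*$.
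\end{prop}

\begin{proof}
Let $\ap_A$ contain $\lambda$ and $y$. The inequalities in \eqref{eq:polyhedron} that are equalities at $\lambda$ are those with $\alpha\in\supp_A(f)$. By Farkas' lemma, the condition \eqref{eq:ss} for $A$ says that $\lambda$ is the point of $C_X\cap\ap_A$ nearest to $y$. So $p_X(y)=\lambda$ implies that $c$ is semistable.

Now suppose that $p_X(y)\ne\lambda$. On the geodesic from $\lambda$ to $p_X(y)$ there is a point $\lambda'\in C_X$ that is adjacent to $\lambda$ and strictly closer to $y$. An apartment containing $\lambda'$ and $y$ also contains $\lambda$, because $P_{\lambda'}\subseteq P_\lambda$. The condition \eqref{eq:ss} fails in this apartment.

It follows that any $X\in\g^*$ lies in the slice of exactly one semistable pair, namely $(\lambda,X|_{\n_\lambda})$ with $\lambda=p_X(y)$.
\end{proof}

\begin{lem}\label{lem:finite}
As $(\lambda,f)$ runs over $\Sigma_y$, the types of the points $\lambda$ form a finite set $\Theta_y$, and $d(\lambda,y)$ takes finitely many values. If $y$ is rational, so is each $\lambda$.
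\end{lem}

\begin{proof}
Conjugate $\lambda$ and $y$ into a fixed apartment. There are finitely many possibilities for the image of $y$. The image of $\lambda$ is its projection to one of the finitely many rational polyhedra \eqref{eq:polyhedron}.
\end{proof}

\subsection{Moving the parameter}

\begin{prop}\label{prop:wall}
For every $y\in\B$ there is $\delta>0$ such that the following hold whenever $d(y,y')<\delta$.
\begin{enumerate}
\item[(a)] For each $c'=(\lambda',f')\in\Sigma_{y'}$, there is exactly one point $\lambda$ with type in $\Theta_y$ and $d(\lambda,\lambda')<\delta$. The point $\lambda'$ is adjacent to $\lambda$.
\item[(b)] There is a map $q:\Sigma_y\to\Sigma_{y'}$ with $[c]\subseteq[q(c)]$. Its fibre over $c'$ consists of all pairs $(\lambda,f)$ with $f|_{\n_{\lambda'}}=f'$, where $\lambda$ is as in (a).
\end{enumerate}
\end{prop}

\begin{proof}
Any two points lie in an apartment, so the distances between points with types in $\Theta_y$ form a finite set. Choose $\delta$ such that $2\delta$ is smaller than every nonzero element of this set. We also require Lemma~\ref{lem:adjacent} to hold with $\epsilon=\delta$ for all types in $\Theta_y$. This gives the uniqueness and the adjacency in (a).

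Let $X\in[c']$. Then $p_X(y')=\lambda'$, and so
\[
d(p_X(y),\lambda')\le d(y,y')<\delta .
\]
The type of $p_X(y)$ lies in $\Theta_y$. This proves existence in (a). It also shows that $p_X(y)=\lambda$ for \emph{every} $X\in[c']$.

Every extension $f$ of $f'$ to $\n_\lambda$ vanishes on $\n_\lambda^+\subseteq\n_{\lambda'}^+$. So $[c']$ is the disjoint union of the slices of the pairs $(\lambda,f)$ with $f$ extending $f'$. All these pairs lie in $\Sigma_y$ by Proposition~\ref{prop:partition}. Since both families of slices partition $\g^*$, each element of $\Sigma_y$ arises from exactly one $c'$.
\end{proof}

\section{The Fourier expansion}\label{sec:expansion}

We return to a global field. In this section we prove Theorem~\ref{thm:main}, assuming convergence over number fields, and then identify its terms.

\subsection{Reduction to a convergence statement}

\begin{lem}\label{lem:abelian}
In the situation of Proposition~\ref{prop:wall}, we have
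\[
\varphi_{c'}(g)=\sum_{q(c)=c'}\varphi_c(g)
\]
for every $c'\in\Sigma_{y'}$. Over a function field, this sum has finitely many nonzero terms.
\end{lem}

\begin{proof}
Let $\lambda$ be the point attached to $c'$. Using \eqref{eq:linear}, regard
\[
h(n)=\int_{[N_\lambda^+]}\varphi(n^+ng)\,dn^+
\]
as a smooth function on the compact abelian group $[\n_\lambda/\n_\lambda^+]$. Its Fourier series is
\[
h(n)=\sum_f\varphi_{(\lambda,f)}(g)\,\psi_{(\lambda,f)}(n).
\]
This series converges absolutely, and it is a finite sum over a function field. Integrate it against $\psi_{c'}^{-1}$ over the subgroup $[\n_{\lambda'}/\n_\lambda^+]$. The left side gives $\varphi_{c'}(g)$. On the right, the terms with $f|_{\n_{\lambda'}}=f'$ survive.
\end{proof}

\begin{thm}\label{thm:convergence}
Let $F$ be a number field, and let $\varphi$ be smooth of uniform moderate growth. For every $y\in\B$ and every compact set $\Omega\subset G(\A)$,
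\[
\sum_{c\in\Sigma_y}\ \sup_{g\in\Omega}|\varphi_c(g)|<\infty .
\]
\end{thm}

\subsubsection{}\label{sss:proof-main}
This is proved in Section~\ref{sec:convergence}. Let us deduce \eqref{eq:main}. Fix $g$. Since $0\in C_X$ for all $X$, the set $\Sigma_0$ consists of the single pair $(0,0)$. Its group $N_0$ is trivial, so \eqref{eq:main} holds for $y=0$.

Over a number field, Theorem~\ref{thm:convergence} allows us to group the terms according to the fibres of $q$. By Lemma~\ref{lem:abelian}, the function $y\mapsto\sum_{c\in\Sigma_y}\varphi_c(g)$ is then locally constant on $\B$. It is constant because $\B$ is connected.

Over a function field, consider the following property of $y$: only finitely many $\varphi_c(g)$ with $c\in\Sigma_y$ are nonzero, and their sum is $\varphi(g)$. By Lemma~\ref{lem:abelian}, it passes from $y$ to every nearby $y'$.

For the converse, cancellation within the fibres of $q$ requires one more argument. We prove the finiteness directly, for all $y$, in \S\ref{ssec:function-field}. Once it is known, the sum is locally constant in $y$ exactly as above.

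\subsection{The shape of the terms}

\subsubsection{}\label{sss:deep}
Choose an apartment containing $y$. For a set $S$ of roots, let $y_S$ be the orthogonal projection of $y$ to $S^\perp$. If the equations $\beta(\mu)=1$ for $\beta\in S$ have a solution, let $\mu_S$ be the unique solution in $\R S$. We call $y$ \emph{deep} if
\[
|\alpha(y_S)|>1+|\alpha(\mu_S)|
\]
for all such $S$ and all roots $\alpha\notin\R S$. This does not depend on the apartment. The linear forms $y\mapsto\alpha(y_S)$ are nonzero, so large multiples of a generic point are deep. Taking $S=\emptyset$ shows that $P_y$ is minimal when $y$ is deep.

\begin{prop}\label{prop:deep}
Let $y$ be deep and let $c=(\lambda,f)\in\Sigma_y$. Let $\ap_A$ contain $\lambda$ and $y$, and put $S=\supp_A(f)$. Then $\lambda=\mu_S+y_S$. The Levi roots of $Q=P_{y_S}$ are the roots in $\R S$, and the unipotent radical of $Q$ is contained in $N_\lambda^+$.
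\end{prop}

\begin{proof}
We have $y-\lambda\in\R S$ and $\beta(\lambda)=1$ for $\beta\in S$. This gives the formula for $\lambda$. If $\alpha\notin\R S$, then $\alpha(y_S)\ne0$, and $\alpha(\lambda)$ has the same sign and absolute value greater than $1$.
\end{proof}

\subsubsection{}
Thus $\varphi_c$ factors through the constant term along $Q$. It vanishes on cusp forms unless $\R S$ contains all roots. Suppose that $c$ is fixed by a noncentral split torus of $P_y$. We may choose $A$ to contain this torus, and then every root of $S$ is trivial on it. Hence $Q\ne G$. This proves the last assertion of Theorem~\ref{thm:main}.

\begin{example}\label{ex:GL}
Let $G=\GL_n$, $V=F^n$, and $y=(t,0,\dots,0)$ with $t>n(n+1)/2$. For $X\in\g\simeq\g^*$, let $k=\dim F[X]e_1$ and $V_i=\operatorname{span}(e_1,\dots,X^{i-1}e_1)$. In a basis adapted to $V_1\subset\dots\subset V_k$, put
\[
\lambda=(x,x-1,\dots,x-k+1,0,\dots,0),\qquad x=\frac tk+\frac{k-1}2 .
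\]
Then $x-k+1>1$ and $\lambda\in C_X$. In every adapted basis, the support of $X|_{\n_\lambda}$ consists of the first $k-1$ simple roots. The first $k-1$ partial sums of $y-\lambda$ are positive, and the others vanish. So \eqref{eq:ss} holds, and $p_X(y)=\lambda$.

Let $U_k$ be the unipotent radical of the standard parabolic of type $(1,\dots,1,n-k)$. Let $\varphi_k$ be the coefficient along $U_k$ for the character $\psi(u_{12}+\dots+u_{k-1,k})$. Then \eqref{eq:main} reads
\[
\varphi(g)=\sum_{k=1}^n\ \sum_{\gamma\in\GL_{n-k}(F)U_k(F)\bs M(F)}\varphi_k(\gamma g).
\]
For a cusp form only $k=n$ remains, and we recover \eqref{eq:PSS}.
\end{example}

\begin{example}\label{ex:Sp4}
Let $G=\mathrm{Sp}_4$ over a number field, with roots $\pm\varepsilon_1\pm\varepsilon_2$ and $\pm2\varepsilon_i$. Take $y=(y_1,y_2)$ with $y_1\gg y_2\gg0$. If a pair contributes to a cusp form, its support spans in every apartment through $\lambda$ and $y$. Its type is therefore $(1,0)$, $(\frac12,\frac12)$ or $(\frac32,\frac12)$.

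For type $(1,0)$, a change of apartment reduces the support to at most one root, so there is no contribution.

For type $(\frac12,\frac12)$, the form $f$ is a symmetric matrix $T$. Choose coordinates in which $y=(a,b)$ with $a>b$, and let $T_{11}$ be the component along $2\varepsilon_1$. Changes of apartment act through the root group of $\varepsilon_1-\varepsilon_2$. They reduce the support to at most one root unless $T_{11}\det T\ne0$. In that case the support can be $\{2\varepsilon_1,2\varepsilon_2\}$, and otherwise it contains $\{2\varepsilon_1,\varepsilon_1+\varepsilon_2\}$. So \eqref{eq:ss} means $b>0$, that is, $P_\lambda$ is the standard Siegel parabolic.

For type $(\frac32,\frac12)$, the form $f$ is generic. Condition \eqref{eq:ss} holds when $y$ has coordinates $(y_1,\pm y_2)$ or $(y_2,y_1)$.

Write $\varphi_T$ for the Siegel coefficients, and $\mathcal W_\chi$ for the Whittaker coefficients. We find that every cusp form satisfies
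\[
\varphi(g)=\sum_{T_{11}\det T\ne0}\varphi_T(g)
+\sum_{\chi\ \mathrm{generic}}\ \sum_{w\in\{1,s_1,s_2\}}\ \sum_{u\in(U\cap w^{-1}Uw)(F)\bs U(F)}\mathcal W_\chi(\dot wug).
\]
\end{example}

\subsection{Proof of Theorem~\ref{thm:small}}

Let $Z$ be the closed set appearing in (i) or (ii). We show that the terms of the stated formula come from distinct semistable pairs, and that they include every semistable pair with $f\in Z$.

\subsubsection{}
Let $S$ be isolated, and put $\lambda=\mu_S+y_S$, where $\mu_S=\frac12\sum_{\beta\in S}\beta^\vee$. Since $y$ is deep, the roots with $\alpha(\lambda)=1$ are those of $S$. Moreover $P_\lambda$ is a Borel subgroup, with unipotent radical $N_\lambda=N_S$. We have
\begin{equation}\label{eq:isolated}
y-\lambda=\sum_{\beta\in S}\frac{\beta(y)-1}{2}\,\beta^\vee ,
\end{equation}
and the coefficients are positive.

Let $f$ have support $S$. The group $(P_\lambda\cap B)(F)$ only rescales the components of $f$, so $(\lambda,f)\in\Sigma_y$. By the Bruhat decomposition, distinct data $(S,f)$ give distinct $U(F)$-orbits of pairs. The stabilizer of $(\lambda,f)$ in $U(F)$ is $(U\cap N_S)(F)$.

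\subsubsection{}
Conversely, let $(\lambda,f)\in\Sigma_y$ with $f\in Z$. After conjugating by $U(F)$, we may assume $\lambda\in\ap_A$. We regard $f$ as an element of $\g$ of $\lambda$-weight $-1$.

Over $\overline F$, the element $f$ is $B$-conjugate to a sum of root vectors for a set $S_0$ of pairwise orthogonal roots. In case (i), this follows from the Bruhat decomposition of the projectivized minimal orbit, and $|S_0|\le1$. In case (ii), it is the classification of the $B$-orbits of nilpotent elements with $(\operatorname{ad}f)^3=0$, due to Gandini, M\"oseneder Frajria and Papi \cite{GMP}.

The span $\R S_0$ contains no roots other than $\pm S_0$. This is clear in case (i). In case (ii), another root $\alpha\in\R S_0$ would satisfy $\alpha(\beta^\vee)=\pm1$ for exactly four $\beta\in S_0$, and $\alpha(\beta^\vee)=0$ for the rest. After reflections in these four roots, $\alpha$ takes the value $4$ on the neutral element $\sum_{\beta\in S_0}\beta^\vee$. This contradicts $(\operatorname{ad}f)^3=0$.

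Hence the stabilizer $B_f$ contains a torus whose centralizer in $G$ has a root system of type $A_1\times\dots\times A_1$. The same is then true of every maximal torus of $B_f$.

\subsubsection{}
Let $A_\lambda$ be the smallest subtorus of $A$ with $\lambda\in X_*(A_\lambda)\otimes\R$. It rescales $f$, so it normalizes $B_f$. Choose a maximal $F$-torus $T$ of $A_\lambda B_f$ containing $A_\lambda$, and a maximal $F$-torus $A'$ of $B$ containing $T$. The torus $A'$ is split and $U(F)$-conjugate to $A$. Its apartment contains $\lambda$ and $y$.

The roots in $S=\supp_{A'}(f)$ are trivial on $(T\cap B_f)^\circ$, which is a maximal torus of $B_f$. So they are pairwise orthogonal, and $\R S$ contains no roots other than $\pm S$. Proposition~\ref{prop:deep} gives $\lambda=\mu_S+y_S$. Then \eqref{eq:isolated} and \eqref{eq:ss} show that $S$ consists of positive roots. Thus $(\lambda,f)$ lies in one of the orbits constructed above, and the result follows from Theorem~\ref{thm:main}.\qed

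\begin{rem}\label{rem:Matumoto}
Suppose that, for some embedding $F\to\mathbb C$, the form $\varphi$ is killed by a two-sided ideal $I\subset\mathcal U(\g\otimes_F\mathbb C)$ whose associated variety lies in $Z$. Then $\varphi$ is supported on $Z$, by the following argument in the style of Matumoto \cite{Ma}.

Let $f\notin Z$. Choose $D\in I$, homogeneous for $\lambda$ and of order $m$, whose symbol does not vanish at $f$. Its weight must be $m$. Every Poincar\'e--Birkhoff--Witt monomial of $D$ then has either a factor of weight greater than $1$, or exactly $m$ factors of weight $1$. Order the factors by decreasing weight. For any right translate $\phi$ of $\varphi$, we find that $0=(D\phi)_c(1)$ is a nonzero multiple of $\phi_c(1)$. Hence $\varphi_c=0$.
\end{rem}

\section{Convergence}\label{sec:convergence}

In this section we prove Theorem~\ref{thm:convergence} and the finiteness statement left open in \S\ref{sss:proof-main}. Both rest on one inequality: for a semistable pair, the size of $f$ bounds the height of $P_\lambda$.

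\subsection{Two reductions}

\begin{lem}\label{lem:rational}
It suffices to prove convergence, or finiteness, for rational $y$.
\end{lem}

\begin{proof}
Fix an apartment $\ap_A$ containing $y$. Every $c\in\Sigma_y$ is $P_y(F)$-conjugate to a pair $(\lambda,f)$ with $\lambda\in\ap_A$. For such a pair, semistability says that $y-\lambda$ lies in
\[
\bigcap_{h\in(P_\lambda\cap P_y)(F)}\ \sum_{\alpha\in\supp_A(hf)}\R_{\ge0}\,\alpha ,
\]
which is a rational polyhedral cone.

Impose the following conditions on $(\lambda_1,y_1)\in\ap_A\times\ap_A$. The difference $y_1-\lambda_1$ lies in this cone, we have $P_{y_1}=P_y$, and each $\alpha(\lambda_1)$ compares with $0$ and $1$ as $\alpha(\lambda)$ does. This system of rational linear equations and inequalities has the solution $(\lambda,y)$, so it has a rational solution. Then $(\lambda_1,f)\in\Sigma_{y_1}$ has the same slice and the same Fourier coefficient as $(\lambda,f)$.

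Only finitely many systems occur, and $P_y(F)$ fixes each $y_1$. So the terms for $y$ inject into the terms for finitely many rational points.
\end{proof}

\subsubsection{}\label{sss:perfect}
We will use Kempf's theorem, which requires a perfect field. Let $F'$ be the perfect closure of $F$; thus $F'=F$ for a number field. The building over $F$ embeds isometrically in the building over $F'$. In positive characteristic, we must show that semistability survives this extension, at least for pairs whose coefficient we need. We avoid this question by treating function fields separately in \S\ref{ssec:function-field}. Until then, $F$ is a number field and $y$ is rational.

\subsection{A height inequality}

\subsubsection{}
We use normalized absolute values, and sup norms $\|\cdot\|_v$ with respect to fixed $F$-bases. For $g\in G(\A)\subseteq\GL(V)(\A)$, put $\|g\|=\prod_v\max(1,\|g\|_v,\|g^{-1}\|_v)$. For a pair $c=(\lambda,f)$, put
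\[
|c|_v=\sup\{|f(Y)|_v: Y\in\n_\lambda(F_v),\ \|Y\|_v\le1\},\qquad |c|=\prod_v\max(1,|c|_v),
\]
where $\|Y\|_v$ is computed in $\g$. The letters $C,k,C_v$ denote positive constants independent of $c$, which may change from line to line. We always have $C_v=1$ for almost all $v$.

\subsubsection{}\label{sss:plucker}
Let $\mu\in\B$ be integral, with weights on $V$ in $[-b,b]$ for an integer $b$. Let $w_\mu$ be a generator of the line
\[
(\det V)^{-b}\otimes\bigotimes_{-b<a\le b}\det V_{\mu\ge a},
\]
viewed inside the corresponding tensor product $R_\mu$ of exterior powers of $V$ and $(\det V)^{-b}$. The stabilizer of this line is $P_\mu$. A maximal split torus of $P_\mu$ acts on it by the character $\langle\mu,\cdot\rangle$. Any $\nu\in\B$ shares an apartment with $\mu$, so
\begin{equation}\label{eq:degree}
\max\{a: w_\mu\in(R_\mu)_{\nu\ge a}\}=\langle\mu,\nu\rangle .
\end{equation}

\subsubsection{}\label{sss:notation}
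By Lemma~\ref{lem:finite}, we may restrict to those $c=(\lambda,f)\in\Sigma_y$ for which $\lambda$ has the type of a fixed point $\lambda_0$, and $\langle\lambda,y\rangle$ has a fixed value. Write $c=\gamma\cdot(\lambda_0,f_0)$ with $\gamma\in G(F)$ and $f_0\in E=(\n_{\lambda_0}/\n_{\lambda_0}^+)^*$.

Choose a positive integer $m$ such that $m\lambda_0$ and $my$ are integral. Put $P=P_{\lambda_0}$, and let $L$ be the centralizer of a cocharacter representing $m\lambda_0$. Let $\chi$ be the character by which $P$ acts on $w_{m\lambda_0}$.

Put $w=w_{my}$, $R=R_{my}$ and $a=m\langle\lambda,y\rangle$. By \eqref{eq:degree}, the vector $\gamma^{-1}w$ lies in $R_{\lambda_0\ge a}$ and has nonzero image $\bar w$ in $\bar R=R_{\lambda_0\ge a}/R_{\lambda_0>a}$. The group $P$ acts on $E$ and $\bar R$ through $L$.

\begin{lem}\label{lem:invariant}
There is a finite set of bihomogeneous polynomials $s$ on $E\oplus\bar R$, defined over $F$, with the following properties. If $s$ has bidegree $(i,j)$, then $j\ge1$ and $s(pe,pz)=\chi(p)^js(e,z)$ for $p\in P$. For every $c$ as above, one of them satisfies $s(f_0,\bar w)\ne0$.
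\end{lem}

\begin{proof}
Let $L$ act on $E\oplus\bar R$ by $l\cdot(e,z)=(le,\chi(l)^{-1}lz)$. We claim that the closure of the orbit of $(f_0,\bar w)$ does not meet $E\oplus0$.

We use Kempf's theorem \cite[\S4]{Ke}. It concerns a connected reductive group acting on an affine variety over a perfect field. If the orbit closure of a rational point meets a closed invariant subvariety defined over that field, then the point has a limit in this subvariety along a rational cocharacter.

So if the claim fails, there is an $F$-cocharacter $\mu$ of $L$ with two properties. All $\mu$-weights of $f_0$ are nonnegative, and the least $\mu$-weight $b$ of $\bar w$ satisfies $b>m\langle\lambda_0,\mu\rangle$. Put $\lambda_t=\lambda_0+t\mu$ for small $t>0$, and $y_0=\gamma^{-1}y$. The first property says that $f_0$ kills $\n_{\lambda_t}^+$. Hence $\lambda_t\in C_X$ for $X\in[(\lambda_0,f_0)]$. By \eqref{eq:degree}, we have $m\langle\lambda_t,y_0\rangle=a+tb$. Therefore
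\[
d(\lambda_t,y_0)^2=d(\lambda_0,y_0)^2+2t\Bigl(\langle\lambda_0,\mu\rangle-\frac bm\Bigr)+t^2\langle\mu,\mu\rangle<d(\lambda_0,y_0)^2 .
\]
Since $(\lambda_0,f_0)\in\Sigma_{y_0}$, this contradicts Proposition~\ref{prop:partition}.

By the claim, some invariant polynomial vanishes on $E\oplus0$ and not at $(f_0,\bar w)$. Choose finitely many bihomogeneous generators of $F[E\oplus\bar R]^L$. Those of positive degree in $\bar R$ generate the ideal of invariants vanishing on $E\oplus0$. They form the required set.
\end{proof}

\begin{prop}\label{prop:height}
The element $\gamma$ can be chosen so that $\|\gamma\|\le C|c|^k$. Moreover, $\sum_{c\in\Sigma_y}|c|^{-n}<\infty$ for large $n$.
\end{prop}

\begin{proof}
There is a compact set $\mathcal K$ with $G(\A)=\mathcal KP(\A)$. Write $\gamma=xp$ with $x\in\mathcal K$ and $p\in P(\A)$. Then
\[
pf_0=x^{-1}f,\qquad p\gamma^{-1}w=x^{-1}w,\qquad \gamma w_{m\lambda_0}=\chi(p)\,xw_{m\lambda_0}.
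\]
It follows that
\[
\|p_vf_0\|_v\le C_v|c|_v,\qquad \|p_v\bar w\|_v\le C_v,\qquad \|\gamma w_{m\lambda_0}\|_v\le C_v|\chi(p_v)|_v .
\]
Take $s$ as in Lemma~\ref{lem:invariant}. The product formula for $s(f_0,\bar w)\in F^\times$ gives
\[
\prod_v|\chi(p_v)|_v^{\,j}=\prod_v|s(p_vf_0,p_v\bar w)|_v\le C|c|^i .
\]
Hence $\prod_v\|\gamma w_{m\lambda_0}\|_v\le C|c|^k$. The left side is the height of $\gamma P$ for the projective embedding of $G/P$ defined by $w_{m\lambda_0}$.

Finitely many Weyl translates of the big cell cover $(G/P)(F)$. Over each of them, $G\to G/P$ has an algebraic section defined over $F$. A morphism of quasi-projective varieties increases heights at most polynomially, since it is given by homogeneous forms on a finite open cover. Choosing $\gamma$ by means of these sections, we get $\|\gamma\|\le C|c|^k$.

The coordinates of $f_0=\gamma^{-1}f$ now have height at most $C|c|^k$ as well. The number of elements of $F$ of height at most $H$ is bounded by a power of $H$. Since $(\gamma,f_0)$ determines $c$, there are at most $CH^k$ pairs with $|c|\le H$. This gives the last assertion.
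\end{proof}

\subsection{Proof of Theorem~\ref{thm:convergence}}

By Proposition~\ref{prop:height}, it suffices to show that $\sup_{g\in\Omega}|\varphi_c(g)|=O(|c|^{-n})$ for every $n$. Let $g\in\Omega$ with $\varphi_c(g)\ne0$.

\subsubsection*{Step 1}
We first bound $|c|_v$ at the finite places. There is a compact open subgroup $K'\subset G(\A_{\mathrm{fin}})$ such that $g^{-1}K'g$ fixes $\varphi$ for all $g\in\Omega$. We have $\varphi_c(ug)=\psi_c(u)\varphi_c(g)$ for $u\in N_\lambda(\A)$. So $\psi_c$ is trivial on $N_\lambda(\A_{\mathrm{fin}})\cap K'$.

The exponential of nilpotent elements of $\operatorname{End}V$ is given by one fixed polynomial. Hence $\exp Y\in K'$ for all $Y\in\n_\lambda(F_v)$ with $\|Y\|_v\le C_v^{-1}$. It follows that $|c|_v\le C_v$ at every finite place.

\subsubsection*{Step 2}
Let $v$ be an archimedean place at which $|c|_v$ is largest. For $Y\in\n_\lambda(F_v)$, write $\psi_v(tf(Y))=e^{\theta t}$ for real $t$. By Step 1, we can choose $Y$ with $\|Y\|_v\le1$ such that
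\[
|c|\le C(1+|\theta|)^k .
\]
Differentiating $\varphi_c(\exp(tY)g)=e^{\theta t}\varphi_c(g)$ gives
\[
\theta^\ell\varphi_c(g)=(D\varphi)_c(g),\qquad D=(\operatorname{Ad}(g_v)^{-1}Y)^\ell .
\]
For fixed $\ell$, the operators $D$ stay in a bounded subset of a finite-dimensional space.

\subsubsection*{Step 3}
Uniform moderate growth means that $|D\varphi(h)|\le C_D\|h\|^\kappa$, with $\kappa$ independent of $D$. We have $(D\varphi)_c(g)=(D\varphi)_{(\lambda_0,f_0)}(\gamma^{-1}g)$, and $[N_{\lambda_0}]$ is compact. So Proposition~\ref{prop:height} gives
\[
(1+|\theta|)^\ell\,|\varphi_c(g)|\le C_\ell\|\gamma\|^\kappa\le C'_\ell|c|^{k\kappa}.
\]
The exponent $k\kappa$ does not depend on $\ell$. Together with Step 2, this gives the required decay.\qed

\subsection{Function fields}\label{ssec:function-field}

Let $F$ be a function field. Here Proposition~\ref{prop:wall} can replace invariant theory, provided that we ask for finiteness uniformly on compact sets. We do this on $\g^*$, where no cancellation can occur.

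\subsubsection{}
Let $\Lambda\subset\g^*(\A)$ be compact. We say that a pair $c=(\lambda,f)$ \emph{meets} $\Lambda$ if some $X\in\Lambda$ restricts to $f$ on $\n_\lambda(\A)$.

\begin{lem}\label{lem:meets}
For given $\varphi$ and $g$, there is a compact set $\Lambda$ that meets every pair $c$ of a given type with $\varphi_c(g)\ne0$.
\end{lem}

\begin{proof}
Write $c=\gamma\cdot(\lambda_0,f_0)$ and $\gamma=xp$, with $x$ in a fixed compact set $\mathcal K$ and $p\in P_{\lambda_0}(\A)$. There is a compact open subgroup $K'$ such that $g^{-1}xK'x^{-1}g$ fixes $\varphi$ for all $x\in\mathcal K$. If $\varphi_c(g)\ne0$, then $\psi\circ(pf_0)$ is trivial on the image of $K'\cap N_{\lambda_0}(\A)$ in $(\n_{\lambda_0}/\n_{\lambda_0}^+)(\A)$. This image is open, so $pf_0$ lies in a fixed compact set. Extend $pf_0$ to $\g(\A)$ by a fixed linear splitting, and apply $x$.
\end{proof}

\begin{prop}\label{prop:ff}
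For every $y$, a compact set $\Lambda$ meets only finitely many $c\in\Sigma_y$.
\end{prop}

\begin{proof}
By the proof of Lemma~\ref{lem:rational}, we may assume that $y$ is rational. Proposition~\ref{prop:wall} alone transports the statement only in one direction, so we argue with heights. Keep the notation of \S\ref{sss:notation}. We proceed in three steps.

\emph{Step 1.} Suppose that infinitely many pairs $c_n=\gamma_n\cdot(\lambda_0,f_n)$ in $\Sigma_y$ meet $\Lambda$. Let $\bar w_n\in\bar R$ be the corresponding vectors. Write $\gamma_n=x_np_n$ with $x_n\in\mathcal K$, and let $l_n\in L(\A)$ be the Levi component of $p_n$. As in the proof of Proposition~\ref{prop:height}, the adelic vectors $l_nf_n$ and $l_n\bar w_n$ stay in fixed compact sets.

For a given $\lambda$, only finitely many pairs $(\lambda,f)$ meet $\Lambda$, since rational points are discrete. There are also finitely many points of bounded height in projective space, and the line through $\gamma_nw_{m\lambda_0}$ determines $\gamma_n\lambda_0$. So, after passing to a subsequence, we have $|\chi(l_n)|\to\infty$.

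\emph{Step 2.} We may multiply $\gamma_n$ on the right by elements of $L(F)$. Fix a minimal parabolic subgroup $P_0\subseteq L$ and a maximal split torus $A_0\subseteq P_0$. By reduction theory \cite{Ha}, we can arrange that $l_n=h_na_n$, where $h_n$ lies in a fixed compact set and $a_n\in A_0(\A)$. Indeed, in a Siegel set the torus component contracts the unipotent component up to a bounded amount, so the latter is absorbed into the compact factor. Fix an idele $z$ with $|z|<1$. Since $F^\times z^{\mathbb Z}$ is cocompact in the ideles, we may also assume that $a_n=\mu_n(z)$ with $\mu_n\in X_*(A_0)$.

Now $a_nf_n$ and $a_n\bar w_n$ stay in fixed compact sets. Pass to a subsequence along which the sets of $A_0$-weights occurring in $f_n$ and in $\bar w_n$ are constant. By the product formula, $\xi(\mu_n)$ is bounded below for each of these weights $\xi$. By Step 1, we have $\langle\lambda_0,\mu_n\rangle\to-\infty$.

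\emph{Step 3.} A linear form that is unbounded below on a polyhedron is negative somewhere on its recession cone. Here that cone is rational. So there is $\mu\in X_*(A_0)$ with $\langle\lambda_0,\mu\rangle<0$, and with $\xi(\mu)\ge0$ for all the weights $\xi$ of $f_n$ and $\bar w_n$.

Thus all $\mu$-weights of $f_n$ are nonnegative, and the least $\mu$-weight $b$ of $\bar w_n$ satisfies $b\ge0>m\langle\lambda_0,\mu\rangle$. These are the two properties from which a contradiction was derived in the proof of Lemma~\ref{lem:invariant}. That computation is valid over any field, and $\mu$ is defined over $F$. So $c_n$ is not semistable, contrary to assumption.
\end{proof}

\subsubsection{}
Lemmas~\ref{lem:finite} and~\ref{lem:meets} and Proposition~\ref{prop:ff} give the finiteness needed in \S\ref{sss:proof-main}. Uniformity on compact sets follows from the smoothness of $\varphi$. This completes the proof of Theorem~\ref{thm:main}.

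\section{The local filtration}\label{sec:local}

In this last section we prove Theorem~\ref{thm:local-intro}. Now $\psi$ is a nontrivial character of $F$.

\subsection{Finite fields}

\subsubsection{}
Let $F$ be finite, and consider the self-adjoint idempotents
\[
e_c=|N_\lambda(F)|^{-1}\sum_{n\in N_\lambda(F)}\psi_c(n)^{-1}n
\]
of the group algebra of $G(F)$. As in Lemma~\ref{lem:abelian}, we have $e_{c'}=\sum_{q(c)=c'}e_c$. So the finite sum $\sum_{c\in\Sigma_y}e_c$ is locally constant in $y$, and therefore equals $1$. Self-adjoint idempotents with sum $1$ are mutually orthogonal. Hence $\pi=\bigoplus_{c\in\Sigma_y}e_c\pi$, and $e_c\pi\simeq\pi_c$.

\subsection{The sheaf of coefficients}

From now on, $F$ is a non-archimedean local field.

\subsubsection{}
Pairs of a given type form a vector bundle over the compact space $(G/P)(F)$. Let $\E$ be the disjoint union of these bundles, with their $F$-analytic topologies. For $\xi\in\pi$, let $\xi_c$ be its image in $\pi_c$.

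We recall two facts from \cite[\S\S1, 5]{BZ1}. First, a smooth representation of an $F$-vector space is the space of compactly supported sections of a sheaf on the dual space. Taking twisted coinvariants along a subspace corresponds to restricting sections to an affine subspace. Second, let $Y'$ be closed in a locally compact totally disconnected space $Y$. Then for any sheaf on $Y$, the sequence
\begin{equation}\label{eq:exact}
0\to\Gamma_c(Y\smallsetminus Y')\to\Gamma_c(Y)\to\Gamma_c(Y')\to0
\end{equation}
is exact.

\subsubsection{}
Apply the first fact to $\pi_{N_\lambda^+(F)}$. It shows that the support $\{c:\xi_c\ne0\}$ meets each fibre of $\E$ in a compact set. The support is stable under a compact open subgroup of $G(F)$, so it meets each of the bundles in a compact set.

The $\pi_c$ are therefore the stalks of a sheaf on $\E$, which is a quotient of the constant sheaf $\pi$. For locally closed $Y\subseteq\E$, we write $\Gamma_c(Y)$ for its compactly supported sections over $Y$. In the situation of Proposition~\ref{prop:wall}, the first fact also gives
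\begin{equation}\label{eq:fibre}
\pi_{c'}=\Gamma_c(q^{-1}(c')).
\end{equation}

\subsubsection{}\label{sss:topology}
For points $\lambda,\mu$ of fixed types, $\langle\lambda,\mu\rangle$ is a constant plus a positive combination of the numbers $\dim(V_{\lambda\ge a}\cap V_{\mu\ge b})$. Hence $d$ is lower semicontinuous on a product of flag varieties.

Put $r_y(X)=d(y,C_X)$. This function on $\g^*$ takes finitely many values. Its sublevel sets are closed, because $\Theta_y$ is finite and flag varieties are compact.

By Proposition~\ref{prop:partition}, a pair $c=(\lambda,f)$ lies in $\Sigma_y^r$ exactly when $d(\lambda,y)\le r$ and $[c]$ meets the open set $\{r_y\ge r\}$. The first condition on $c$ is closed and the second is open. So $\Sigma_y^r$ is locally closed in $\E$.

\subsubsection{}
Let $\pi^{\ge r}$ be the set of $\xi\in\pi$ that vanish on $\Sigma_y^s$ for all $s<r$. Define $\pi^{>r}$ in the same way, with $s\le r$. These subspaces are stable under $P_y(F)$.

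\begin{thm}\label{thm:local}
We have $\pi^{\ge0}=\pi$, and $\pi^{\ge r}=0$ for large $r$. For every $r$, the map $\xi\mapsto(\xi_c)_c$ induces an isomorphism of $P_y(F)$-modules
\[
\pi^{\ge r}/\pi^{>r}\xrightarrow{\ \sim\ }\Gamma_c(\Sigma_y^r).
\]
\end{thm}

In Example~\ref{ex:GL} with $t$ large, the nonempty sets $\Sigma_y^r$ are the $n$ mirabolic orbits, in the order of increasing $k$. We recover the Bernstein--Zelevinsky filtration.

\subsection{Proof of Theorem~\ref{thm:local}}

\subsubsection*{Step 1}
We construct the map and show that it is injective. For $\xi\ne0$, let $D(\xi)$ be the set of $\lambda$ such that $\xi$ has nonzero image in $\pi_{N_\lambda^+(F)}$. Equivalently, $\xi_{(\lambda,f)}\ne0$ for some $f$. This set contains $0$. It meets each apartment in a union of closed faces of the arrangement $\{\alpha=1\}$. In apartments through $y$, the distances from $y$ to such faces take finitely many values. So the distance $r(\xi)$ from $y$ to $D(\xi)$ is attained.

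Let $c=(\lambda,f)$ satisfy $\xi_c\ne0$ and $d(\lambda,y)=r(\xi)$. We claim that $c$ is semistable. If not, the proof of Proposition~\ref{prop:partition} gives a point $\lambda'$, adjacent to $\lambda$ and closer to $y$, such that $f$ kills $\n_{\lambda'}^+$. Then $\pi_c$ is a quotient of $\pi_{N_{\lambda'}^+(F)}$, so $\lambda'\in D(\xi)$. This is a contradiction.

It follows that a nonzero $\xi$ lies in $\pi^{\ge r}$ if and only if $r(\xi)\ge r$, and that $\pi^{\ge r}=0$ for large $r$. Let $\xi\in\pi^{\ge r}$. The part of its support with types in $\Theta_y$ and $d(\lambda,y)\le r$ is compact. By the claim, it is contained in $\Sigma_y^r$. We obtain an injection
\[
\iota_y^r:\pi^{\ge r}/\pi^{>r}\hookrightarrow\Gamma_c(\Sigma_y^r).
\]

\subsubsection*{Step 2}
The maps $\iota_0^r$ are surjective. Since $\B$ is connected, it suffices to show that the $\iota_y^r$ are all surjective if and only if the $\iota_{y'}^{r'}$ are, for $y'$ close to $y$. Take $y'$ as in Proposition~\ref{prop:wall}. Put $Y'=\Sigma_{y'}^{r'}$ and $Y=q^{-1}(Y')$.

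The map $q:Y\to Y'$ is continuous. Indeed, let $c_n\to c=(\lambda,f)$ in $Y$, and write $q(c_n)=(\lambda_n',f_n')$. Let $\lambda''$ be a limit point of the $\lambda_n'$ in a flag variety. Then $d(\lambda'',y')\le r'$. Moreover $\n_{\lambda''}^+$ is contained in $\n_\lambda$ and is killed by $f$. For $X\in[c]$, we thus have $\lambda''\in C_X$, while $r_{y'}(X)=r'$. Hence $\lambda''=p_X(y')$, and so $q(c_n)\to q(c)$.

If $\Omega\subseteq Y'$ is compact, then $q^{-1}(\Omega)$ is closed in $\E$. Indeed, suppose that $c_n\to(\lambda,f)$ in $\E$ and $q(c_n)\to(\lambda',f')\in\Omega$. The type of $\lambda$ lies in $\Theta_y$. We have $d(\lambda,\lambda')\le d(y,y')$ by semicontinuity, and $f$ extends $f'$. By Proposition~\ref{prop:wall}, the pair $(\lambda,f)$ lies in the fibre over $(\lambda',f')$.

\subsubsection*{Step 3}
We have $|r_y-r_{y'}|\le d(y,y')$. So for $y'$ close enough to $y$, each value $r'$ of $r_{y'}$ lies over a single value $r$ of $r_y$, in an order-preserving way. By \eqref{eq:fibre}, the filtration of $\pi$ for $y'$ refines the filtration for $y$.

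The sets $Y$, for the values $r'$ lying over $r$, partition $\Sigma_y^r$. Their unions over initial segments of values are closed in $\Sigma_y^r$, by \S\ref{sss:topology}. By \eqref{eq:exact}, they filter $\Gamma_c(\Sigma_y^r)$ with graded pieces $\Gamma_c(Y)$. This filtration pulls back under $\iota_y^r$ to the filtration for $y'$. On graded pieces, $\iota_y^r$ induces the composite of $\iota_{y'}^{r'}$ with the pullback
\[
q^*:\Gamma_c(Y')\to\Gamma_c(Y).
\]
The pullback is well defined by Step 2, since the support of a vector is compact in each type. It remains to show that $q^*$ is bijective.

\subsubsection*{Step 4}
Injectivity follows from \eqref{eq:fibre}. For surjectivity, let $s\in\Gamma_c(Y)$ and $c'\in Y'$. By \eqref{eq:fibre}, some $\xi\in\pi$ agrees with $s$ on $q^{-1}(c')$. Let $\Omega$ be a compact open neighbourhood of $c'$. On $q^{-1}(\Omega)$, the section $s-\xi$ has compact support, and the image of this support under $q$ misses $c'$. After shrinking $\Omega$, we therefore have $s=\xi$ on $q^{-1}(\Omega)$.

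Finitely many disjoint compact open sets of this kind cover the image of the support of $s$. The corresponding vectors define an element of $\Gamma_c(Y')$ whose pullback is $s$.\qed

\end{document}
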